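\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Steady states on coadjoint orbits]{Steady States of the 2D incompressible Euler equations on Coadjoint Orbits with Elliptic and Hyperbolic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which coadjoint orbits of the two-dimensional Euler equations contain a smooth steady state. Near a non-degenerate flow without stagnation points, Choffrut and \v Sver\'ak proved that every orbit does. We show that this remains true with one elliptic point and is false as soon as the vorticity has a saddle. In particular, a generic orbit on $\mathbb{T}^2$ contains no smooth steady state at all.
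\end{abstract}

\maketitle

\section{Introduction and Notation}
\subsection{Introduction}
Let $M$ be a compact, connected, oriented Riemannian surface, for instance $\mathbb{T}^2$ or the closure of a smooth bounded planar domain. The velocity $u$ of an ideal fluid on $M$ is divergence-free and tangent to $\partial M$, and its vorticity is transported:
\begin{equation}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \omega=\curl u.
\end{equation}
Let $\mathcal D$ be the group of smooth diffeomorphisms of $M$ that preserve area and orientation. For $\Phi\in\mathcal D$ and a velocity field $w$, let $\Phi^*w$ be the velocity field whose circulation along each closed curve $\gamma$ equals that of $w$ along $\Phi(\gamma)$. It is the Leray projection of the pull-back of $w$, viewed as a $1$-form, and $\curl\Phi^*w=(\curl w)\circ\Phi$. By Kelvin's theorem, the solution with smooth datum $w$ never leaves the \emph{coadjoint orbit}
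\[
\mathcal O(w)=\{\Phi^*w:\Phi\in\mathcal D\}.
\]
Arnold \cite{A} showed that the steady states are the critical points of the kinetic energy on these orbits. In finite dimensions, a non-degenerate critical point on a regular leaf of a foliation persists on the nearby leaves. This suggests the classical picture in which steady states are locally parametrized by orbits, with one steady state on each (see \cite{AK,CS}). A basic question is whether the picture is correct.

On the positive side, the authors of \cite{CS} proved it by a Nash--Moser scheme near non-degenerate steady states \emph{without stagnation points} in annular domains. The assumption is restrictive, since every flow in a simply connected domain has a stagnation point. Other descriptions of the steady states near a given one, in terms of the domain and the vorticity profile, are found in \cite{WV,CDG,DS}. If diffeomorphisms are replaced by measurable rearrangements, steady states can be obtained by maximizing the energy \cite{B}, but they need not lie on the orbit.

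On the negative side, the authors of \cite{GK} found orbits that contain no steady state for any metric. The authors of \cite{IK} then characterized the orbits with generic Morse vorticity that contain a steady state for \emph{some} metric. Their criterion consists of sign conditions on circulations, and it holds on open sets of orbits with saddles. It does not say whether such an orbit contains a steady state for the metric that is given. To our knowledge, the correspondence of \cite{CS} has remained open both for elliptic and for hyperbolic stagnation points. For a generic obstruction of a different nature in three dimensions see \cite{EP}, and for generic behavior of the time-dependent problem see \cite{AS}.

This paper treats both cases. We build on the work of Elgindi and Huang \cite{EH}, who constructed steady states near the Bahouri--Chemin patch. Their main observation is that a thin layer around a separatrix has small area, so that a change of the vorticity inside the layer hardly moves the stream function. They combined this with the Schauder theorem in a small $C^1$ ball. (See \cite{HT,HTZ} for later constructions of singular steady patches.) We use the fixed point argument to produce steady states. We use the thin layer estimate, at all scales at once, to rule them out.

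\subsection{Main results}
Our first theorem extends the correspondence to simply connected domains. Here $P$ denotes the time average along the streamlines of $\psi_*$.

\begin{theorem}\label{main}
Let $\Omega\subset\mathbb R^2$ be smooth, bounded and simply connected. Let $\psi_*\in C^\infty(\overline\Omega)$ vanish on $\partial\Omega$ and solve $\omega_*:=\Delta\psi_*=F(\psi_*)$, with $F$ smooth and $F'$ nowhere zero. Assume that:
\begin{itemize}
\item $\psi_*$ has exactly one critical point in $\overline\Omega$, and it is non-degenerate;
\item the operator $L\phi:=\Delta\phi-F'(\psi_*)(\phi-P\phi)$ is injective on $H^2\cap H^1_0(\Omega)$.
\end{itemize}
Then there are $\epsilon_0,\epsilon_1>0$ with the following property. If $f\in C^\infty(\overline\Omega)$ is constant on $\partial\Omega$ and $\|f-\omega_*\|_{C^2}<\epsilon_0$, there is exactly one smooth steady stream function $\psi$ such that
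\[
\psi|_{\partial\Omega}=0,\qquad\|\psi-\psi_*\|_{C^2}<\epsilon_1,\qquad \Delta\psi=f\circ\Phi\ \text{ for some }\Phi\in\mathcal D .
\]
\end{theorem}

\begin{remark}
The injectivity of $L$ is the analogue of the transversality condition in \cite{CS}. It is automatic if $F'>-\lambda_1(\Omega)$, because
$-\int\phi L\phi=\int|\nabla\phi|^2+\int F'(\psi_*)(\phi-P\phi)^2$.
For example, the theorem applies to the solution of $\Delta\psi_*=1+a\psi_*$ in an ellipse, for small $a\ne0$.
\end{remark}

Our second theorem is the main one. Let $\mathcal X$ be the Fr\'echet space of smooth divergence-free fields that are tangent to $\partial M$ and whose vorticity is locally constant on $\partial M$. Let $\mathcal H\subset\mathcal X$ be the open set of fields whose vorticity is a Morse function with at least one saddle and with no critical point on $\partial M$.

\begin{theorem}\label{main2}
For every $M$ and every fixed smooth metric, the set of $w\in\mathcal H$ such that $\mathcal O(w)$ contains a steady state is meagre in $\mathcal X$.
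\end{theorem}

On a closed surface of positive genus every Morse function has a saddle, so $\mathcal H$ is open and dense. This gives the following.

\begin{corollary}
On $\mathbb T^2$, and on any closed surface of positive genus, the orbit of a Baire-generic smooth velocity field contains no steady state. The kinetic energy has no critical point on such an orbit, and in particular no maximum or minimum.
\end{corollary}

\begin{remark}
Theorem \ref{main2} concerns the whole orbit and assumes no non-degeneracy. It shows that the correspondence fails near every steady state in $\mathcal H$, however stable. A planar Morse vorticity that is locally constant and non-critical on the boundary either has a saddle, or has one extremum in a simply connected domain, or has no critical point in an annular domain. These are the settings of Theorem \ref{main2}, Theorem \ref{main} and \cite{CS}, respectively. We make no claim about rearrangements by maps of finite regularity.
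\end{remark}

\subsection{Main ideas of the paper}
Without saddles, an orbit is described by the vorticity as a function $W$ of the area enclosed by its level curves. The problem becomes
\[
\Delta\psi(x)=W\big(|\{\psi<\psi(x)\}|\big),
\]
an equation of a type known from plasma physics \cite{MT}. Distribution functions are also the starting point of \cite{CS}. We find a fixed point in a small $C^1$ ball and prove afterwards that it is smooth. No Nash--Moser iteration is needed.

Near a saddle, the integral of a smooth function over the streamline at level $r$ above or below the separatrix has an expansion $\sum_j(a_j\log r+b_j)r^j$. Such expansions describe the invariants of the orbit \cite{DMT}, and a general perturbation can change the $b_j$ freely. For a steady perturbation, the change of vorticity is a first integral plus a multiple of the change $\varphi$ of the stream function. For a smooth first integral, the $b_j$ are determined by the $a_j$. Thus any independent change of $b_j$ must come from $\varphi$.

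Now perturb the orbit in a layer of width $\delta$ around the separatrix. This can change $b_j$ by $\delta^{-j}$. Such layers have area $O(\delta\log\frac1\delta)$, and we deduce that $\varphi$ contributes only $O(\delta^{-j+1/4})$. We obtain one obstruction for each $j\geq1$. Since there are infinitely many, they cannot be compensated by the finitely many degrees of freedom that a degenerate steady state may have. A counting argument, in the spirit of the Sard--Smale theorem \cite{S}, finishes the proof.

\subsection{Organization of the paper}
Theorem \ref{main} is proved in Section 2 and Theorem \ref{main2} in Section 3. The two sections are independent. Appendix A contains the proofs of four elementary lemmas.

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item $\nabla^\perp$: the gradient rotated by $\pi/2$, so that $\curl\nabla^\perp=\Delta$.
\item $I,T,P$: on a regular closed level curve $\gamma$ of a function $g$,
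\[
I\phi=\oint_\gamma\phi\,\frac{d\ell}{|\nabla g|},\qquad T=I1,\qquad P\phi=\frac{I\phi}{T}.
\]
We write $I_g,T_g$ when $g$ varies. We view these as functions of the level or of the point. By the co-area formula, $P$ has norm one on every $L^q$.
\item $\mathcal X$ and $\mathcal D$ carry the $C^\infty$ topology. Both are separable and metrizable, and $d$ denotes a metric on either. The map $(w,\Phi)\mapsto\Phi^*w$ is continuous, and linear in $w$.
\item $\Pi_Nv\in\mathbb R^N$: the first $N$ coefficients of $v$ in a fixed orthonormal basis of the $L^2$ vector fields on $M$.
\item $C$: a positive constant that depends only on the reference steady state and on regularity indices.
\end{itemize}

\section{Steady states on orbits with an elliptic point}
In this section we prove Theorem \ref{main}. We first rewrite it as a non-local elliptic equation. We then solve the equation in low regularity, and finally show that the solution is smooth.

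\subsection{The area function and some technical lemmas}
Call $g\in C^\infty(\overline\Omega)$ \emph{elliptic} if it is constant on $\partial\Omega$ and has exactly one critical point in $\overline\Omega$, which is non-degenerate. Let $A_g(x)$ be the area enclosed by the level curve of $g$ through $x$. Let $B$ be the disk centered at $0$ with $|B|=|\Omega|$. The following normal form is classical, and we recall its proof in the Appendix.

\begin{lemma}\label{normal}
If $g$ is elliptic, there are an area- and orientation-preserving diffeomorphism $\Theta_g:\overline\Omega\to\overline B$ and $W_g\in C^\infty([0,|\Omega|])$, with $W_g'$ nowhere zero, such that $A_g=\pi|\Theta_g|^2$ and $g=W_g(A_g)$.
\end{lemma}

We may assume that the critical point $x_*$ of $\psi_*$ is a minimum. In the coordinates $y=\Theta_{\psi_*}(x)$, the functions $\psi_*$ and $\omega_*$ are radial and $P$ is the angular average. In particular, $P$ is bounded on $C^1$.

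Let $\mathcal N$ be a small $C^2$ ball around $\psi_*$ among the functions vanishing on $\partial\Omega$. Each $\psi\in\mathcal N$ has a single critical point $y_\psi$, and $(y-y_\psi)\cdot\nabla\psi$ is comparable to $|y-y_\psi|^2$. In polar coordinates around $y_\psi$, the curve $\{\psi=c\}$ is therefore a graph $\varrho=\varrho(c,\vartheta)$, and
\begin{equation}\label{polar}
I_\psi\phi(c)=\int_0^{2\pi}\frac{\varrho\,\phi}{\partial_\varrho\psi}\Big|_{\varrho=\varrho(c,\vartheta)}d\vartheta,\qquad \frac1C\le T_\psi\le C .
\end{equation}
We put $A_\psi(x)=|\{\psi<\psi(x)\}|$, which agrees with the earlier definition.

\begin{lemma}[Properties of the area function]\label{area}
Let $\psi,\psi'\in\mathcal N$.
\begin{itemize}
\item[(a)] $\|A_\psi\|_{\rm Lip}\le C$ and $\|A_{\psi'}-A_\psi\|_{L^\infty}\le C\|\psi'-\psi\|_{L^\infty}$.
\item[(b)] Suppose that $\psi_k,\psi_k'\to\psi_*$ in $\mathcal N$, $\epsilon_k>0$, and $(\psi_k'-\psi_k)/\epsilon_k\to\phi$ uniformly. Then $(A_{\psi_k'}-A_{\psi_k})/\epsilon_k\to T_{\psi_*}(\phi-P\phi)$ boundedly and pointwise in $\Omega\setminus\{x_*\}$.
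\item[(c)] If $\psi\in C^{n,1/2}(\overline\Omega)$ with $n\ge2$, then $A_\psi\in C^{n-1,1/2}(\overline\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
On the range of $\psi$, the function $c\mapsto|\{\psi<c\}|$ has derivative $T_\psi\le C$. Also $\{\psi'<\psi'(x)\}\subset\{\psi<\psi(x)+2\|\psi'-\psi\|_{L^\infty}\}$. This gives (a). If $\psi_s=\psi+s\phi$ and $x$ is a non-critical interior point, then
\begin{equation}\label{dA}
\frac{d}{ds}A_{\psi_s}(x)=\phi(x)\,T_{\psi_s}(\psi_s(x))-I_{\psi_s}\phi(\psi_s(x)).
\end{equation}
We integrate this along the segment from $\psi_k$ to $\psi_k'$. The level curves through $x$ converge in $C^1$ to that of $\psi_*$, and (b) follows.

For (c), note that $|\{\psi<c\}|=\frac12\int\varrho(c,\vartheta)^2d\vartheta$. Hence $A_\psi$ is $C^{n,1/2}$ away from $y_\psi$, up to the boundary. To study $y_\psi$, translate it to $0$ and subtract the constant $\psi(y_\psi)$. Let $q$ be the Taylor polynomial of $\psi$ of degree $n$. By Lemma \ref{normal}, applied to a small sublevel component of $q$, the function $A_q$ is smooth near $0$.

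For small $\lambda$ and $0\leq s\leq1$, the functions $\lambda^{-2}(q+s(\psi-q))(\lambda y)$ are uniformly convex and bounded in $C^{n,1/2}$ on any fixed ball. Their $s$-derivative is $O(\lambda^{n-3/2})$ in $C^{n,1/2}$. Apply \eqref{polar} and \eqref{dA} to this family. For $D=A_\psi-A_q$ we obtain
\[
\|\lambda^{-2}D(\lambda\,\cdot)\|_{C^{n-1,1/2}(\{1\le|y|\le4\})}=O(\lambda^{n-3/2}).
\]
Thus $|\nabla^iD(y)|=O(|y|^{n+1/2-i})$ for $i\le n-1$, and $\nabla^{n-1}D$ is uniformly $C^{1/2}$ on dyadic annuli. It follows that $D\in C^{n-1,1/2}$ near $0$.
\end{proof}

Since $F'\neq0$, the function $\omega_*$ is elliptic, and so is every $f$ as in Theorem \ref{main}. Write $W_*=W_{\omega_*}$. Differentiating $F(\psi_*)=W_*(A_{\psi_*})$ gives
\begin{equation}\label{chain}
W_*'(A_{\psi_*})\,T_{\psi_*}=F'(\psi_*).
\end{equation}
Formula \eqref{polar} also applies to one of $\pm f$, and $|W_f'|=1/T_f$. Hence $\|W_f\|_{\rm Lip}\le C$. Moreover, as $f\to\omega_*$ in $C^2$,
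\begin{equation}\label{Wconv}
W_f\to W_*\text{ uniformly},\qquad W_f'\to W_*'\text{ locally uniformly in }(0,|\Omega|).
\end{equation}

\subsection{On the existence and uniqueness in low regularity}
\begin{theorem}\label{step1}
There are $\epsilon_0,\epsilon_1>0$ such that, for $f$ as in Theorem \ref{main}, the problem
\begin{equation}\label{nonlocal}
\Delta\psi=W_f(A_\psi),\qquad \psi|_{\partial\Omega}=0,
\end{equation}
has exactly one solution with $\|\psi-\psi_*\|_{C^2}<\epsilon_1$. It belongs to $\mathcal N\cap C^{2,1/2}(\overline\Omega)$.
\end{theorem}

\begin{proof}
\emph{Uniqueness.} If this fails for all $\epsilon_0,\epsilon_1$, there are $f_k\to\omega_*$ and pairs of distinct solutions $\psi_k,\psi_k'\to\psi_*$ in $C^2$. Let $\phi_k=(\psi_k'-\psi_k)/\|\psi_k'-\psi_k\|_{L^\infty}$. By Lemma \ref{area}(a), $\Delta\phi_k$ is bounded. A subsequence therefore converges in $C^1$, and weakly in $H^2$, to some $\phi\ne0$. Lemma \ref{area}(b), \eqref{chain} and \eqref{Wconv} give $L\phi=0$, a contradiction. This fixes $\epsilon_1$, which we take smaller than the radius of $\mathcal N$.

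\emph{Existence.} By the Fredholm alternative, $L:W^{2,4}\cap W^{1,4}_0\to L^4$ is invertible. The function $\psi_*+\varphi$ solves \eqref{nonlocal} exactly when $\varphi$ is a fixed point of
\[
\mathcal T\varphi=L^{-1}\big[W_f(A_{\psi_*+\varphi})-\omega_*-F'(\psi_*)(\varphi-P\varphi)\big].
\]
Consider the compact convex subset of $C^1$ given by
\[
\mathcal K_\epsilon=\{\varphi:\ \varphi|_{\partial\Omega}=0,\ \|\varphi\|_{C^1}\le\epsilon,\ \|\varphi\|_{C^{2,1/2}}\le C_1\}.
\]
To choose $C_1$, observe that $\tilde\varphi=\mathcal T\varphi$ satisfies
\[
\Delta\tilde\varphi=W_f(A_{\psi_*+\varphi})-\omega_*+F'(\psi_*)(1-P)(\tilde\varphi-\varphi).
\]
If $\psi_*+\varphi\in\mathcal N$ and $\|\varphi\|_{C^1},\|\tilde\varphi\|_{C^1}\le1$, the right side has Lipschitz norm at most $C$. We let $C_1$ be the resulting bound for $\|\tilde\varphi\|_{C^{2,1/2}}$.

As $\epsilon\to0$, the set $\mathcal K_\epsilon$ shrinks to $0$ in $C^2$. We claim that
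\[
\sup_{\varphi\in\mathcal K_\epsilon}\|W_*(A_{\psi_*+\varphi})-\omega_*-F'(\psi_*)(\varphi-P\varphi)\|_{L^4}=o(\epsilon).
\]
Indeed, if $\epsilon_k\to0$ and $\varphi_k\in\mathcal K_{\epsilon_k}$, a subsequence of $\varphi_k/\epsilon_k$ converges uniformly. Lemma \ref{area}(b), \eqref{chain} and dominated convergence then give the claim. Consequently
\[
\|\mathcal T\varphi\|_{C^1}\le o(\epsilon)+C\|W_f-W_*\|_{L^\infty}\qquad\text{on }\mathcal K_\epsilon .
\]
Fix $\epsilon\le1$ so that the first term is at most $\epsilon/2$ and $\mathcal K_\epsilon$ lies in the open $C^2$ ball of radius $\epsilon_1$. Then choose $\epsilon_0$ so that the second term is at most $\epsilon/2$. Now $\mathcal T$ maps $\mathcal K_\epsilon$ to itself, and it is continuous by Lemma \ref{area}(a). The Schauder theorem gives a fixed point.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{main}}
Let $\psi$ be given by Theorem \ref{step1}. If $\psi\in C^{n,1/2}$, then $\Delta\psi\in C^{n-1,1/2}$ by Lemma \ref{area}(c), so $\psi\in C^{n+1,1/2}$. Hence $\psi$ is smooth and elliptic. It is steady because $\Delta\psi$ is constant on its level curves. For $\Phi=\Theta_f^{-1}\circ\Theta_\psi\in\mathcal D$ we have $f\circ\Phi=W_f(A_\psi)=\Delta\psi$.

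Conversely, let $\psi'$ be any steady stream function as in the theorem, with $\Delta\psi'=f\circ\Phi'$. The elliptic function $f\circ\Phi'$ is constant on the level curves of $\psi'$, so the two functions have the same level curves. Thus $\Delta\psi'=W_f(A_{f\circ\Phi'})=W_f(A_{\psi'})$, and $\psi'=\psi$ by Theorem \ref{step1}. \qed

\section{Orbits with a hyperbolic point}
In this section we prove Theorem \ref{main2}. The only property of steady states that we use is $u\cdot\nabla\omega=0$. Let $\mathcal G\subset\mathcal H$ consist of the fields such that:
\begin{itemize}
\item the critical values of the vorticity are distinct and non-zero, and its boundary values are non-zero;
\item the circulation along each component of the zero set of the vorticity is non-zero.
\end{itemize}
The set $\mathcal G$ is open and invariant under $\mathcal D$. It is also dense in $\mathcal H$. The first condition is achieved by adding to the vorticity a small function that is locally constant near the critical points and near $\partial M$. For the second, take a closed $1$-form with period $1$ in an annulus around the component, cut it off, and add a small multiple of its Leray projection. This changes the circulation along that component only, and does not change the zero set.

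The following theorem restricts the directions in which steady states can follow a change of the orbit.

\begin{theorem}\label{rigid}
Let $u\in\mathcal G$ be steady. There are an integer $N\geq 1$ and a closed set $\mathcal C\subset\mathcal X$, invariant under multiplication by scalars, with the following properties.
\begin{itemize}
\item[(i)] Let $t_k\to0^+$, $h_k\to h$ in $\mathcal X$, and $\Psi_k\to{\rm id}$ in $\mathcal D$. If the fields $u_k=\Psi_k^*(u+t_kh_k)$ are steady and $\Pi_N(u_k-u)=o(t_k)$, then $h\in\mathcal C$.
\item[(ii)] $\mathcal X$ has subspaces of every finite dimension that meet $\mathcal C$ only at $0$.
\end{itemize}
\end{theorem}

We prove Theorem \ref{rigid} in the next three subsections and then deduce Theorem \ref{main2}.

\subsection{Properties of the steady state and some technical lemmas}
Fix a steady $u\in\mathcal G$. Put $\omega=\curl u$ and $Y=\nabla^\perp\omega\cdot\nabla$. From now on $I,T,P$ refer to $\omega$. Thus $I\phi$ is the time integral of $\phi$ over a periodic orbit of $Y$, and $T$ is the period.

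Since $u\cdot\nabla\omega=0$, we have
\begin{equation}\label{m}
u=m\nabla^\perp\omega,\qquad Ym=0,\qquad \omega=m\Delta\omega+\nabla m\cdot\nabla\omega .
\end{equation}
The function $m$ is smooth also at the critical points. Indeed, $\partial_1\omega$ and $\partial_2\omega$ are local coordinates there, and $u^1\partial_1\omega+u^2\partial_2\omega=0$ shows that $u^1$ is divisible by $\partial_2\omega$. The critical values are non-zero, so $m\ne0$ at the critical points by \eqref{m}. If $m$ vanishes on a regular level curve, the circulation along it is zero. Then $\omega\neq0$ on it, and \eqref{m} gives $\nabla m\ne0$. Hence $m$ vanishes only on finitely many regular level curves, and only to first order.

Remove from $M$ the boundary and the components of level sets that contain critical points. What remains is a finite union of open annuli $M_e$. Each is fibered by closed curves $\{\omega=c\}$, with $c_e^-<c<c_e^+$. On $M_e$ we write
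\[
r=\min(\omega-c_e^-,\,c_e^+-\omega).
\]
By the Morse lemma, these curves have bounded length, and
\begin{equation}\label{basic}
|\nabla\omega|\ge\frac{\sqrt r}{C},\qquad \frac1C\le T\le C(1+|\log r|),\qquad\Big|\frac{d}{dc}I\phi\Big|\le \frac{C}{r^2}\|\phi\|_{C^1}.
\end{equation}
The last bound follows from $\frac d{dc}I\phi=I\big({\rm div}(\phi\nabla\omega/|\nabla\omega|^2)\big)$. Integrating the bound on $T$ gives the level set estimate
\begin{equation}\label{levelset}
|\{r\le\delta\}|\le C\delta(1+|\log\delta|).
\end{equation}

Fix a saddle $p$ and put $\tau=\omega-\omega(p)$. The component $\Sigma$ of $\{\tau=0\}$ through $p$ is a figure eight. Choose coordinates around $p$, defined on a neighborhood of the square $|x|,|y|\le\ell<1$, in which $\tau=xy$. If the area element is $\mu\,dx\,dy$, then $Y=\pm\mu^{-1}(x\partial_x-y\partial_y)$.

Let $U$ be the component of $\{|\tau|<r_0\}$ containing $\Sigma$, with $r_0<\ell^2$ small. Then $\overline U$ is a sphere with three holes, and $U\setminus\Sigma$ consists of three annuli on which $r=|\tau|$. Since $m=m(p)\neq0$ on $\Sigma$, we may assume that $V=1/m$ is smooth on $\overline U$. The first Dirichlet eigenvalue of $U$ tends to infinity as $r_0\to0$. We fix $r_0$ so small that the Dirichlet problem for $\Delta-V$ on $U$ is uniquely solvable.

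For a function $\phi$ on $U$, we regard $I\phi$ as a function of $r\in(0,r_0)$ with values in $\mathbb R^3$, one component for each annulus. Throughout,
\[
\sigma\in\{-\tfrac14,\tfrac14,\tfrac34,\tfrac54,\dots\}.
\]
Suppose that a function $E:(0,r_0)\to\mathbb R^3$ has an expansion
\[
E(r)=\sum_{0\le i<\sigma}\big(a_i(E)\log r+b_i(E)\big)r^i+E_\sigma(r),\qquad E_\sigma=O(r^\sigma).
\]
The coefficients are then unique, and we set
\[
\|E\|_\sigma=\sum_{0\le i<\sigma}\big(|a_i(E)|+|b_i(E)|\big)+\sup_{0<r<r_0}r^{-\sigma}|E_\sigma(r)| .
\]
These norms are complete, and $\|E\|_\sigma\le C\|E\|_{\sigma'}$ for $\sigma<\sigma'$. The next three lemmas are proved in the Appendix.

\begin{lemma}[Expansion at scale $\delta$]\label{expansion}
Let $\sigma>0$ and $0<\delta\le r_0/2$. Suppose that $\phi$ is continuous with $|\phi|\le1$ on $U$, and that on $U\cap\{|\tau|\le\delta\}$ it is smooth with
\[
|\nabla^i\phi|\le\Big(\frac{\sqrt\delta+\dist(\cdot,p)}{\delta}\Big)^i,\qquad i\le2\lceil\sigma\rceil .
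\]
Then $\|I\phi\|_\sigma\le C\delta^{-\sigma}(1+|\log\delta|)$. In particular, $\|I\phi\|_\sigma\le C\|\phi\|_{C^{2\lceil\sigma\rceil}}$ for all smooth $\phi$. Moreover, all three components of $a_0(T)$ are non-zero.
\end{lemma}

\begin{lemma}[Interpolation]\label{interp}
For $\sigma>0$ and $0<s<r_0/2$,
\[
\|E\|_\sigma\le C(1+|\log s|)^2\Big(s\|E\|_{\sigma+1}+s^{-\sigma}\sup_{r\ge s}|E(r)|\Big).
\]
\end{lemma}

\begin{lemma}[Approximate first integrals]\label{division}
Let $G_k\in C^\infty(\overline U)$ satisfy $YG_k\to0$ in $C^\infty(\overline U)$. For each $j\geq 0$ we can write
\[
G_k=q_k(\tau)+G_k'+\tau^{j+1}G_k'',
\]
where $q_k$ is a polynomial of degree at most $j$, the functions $G_k',G_k''$ are smooth, and $G_k'\to0$ and $YG_k''\to0$ in $C^\infty(\overline U)$.
\end{lemma}

\subsection{The thin layer estimate}
The next lemma is where we use the idea of \cite{EH}. It says that the stream function has an expansion of higher order than its source.

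\begin{lemma}[Key estimate]\label{key}
For each $\sigma$ there is $n$ with the following property. Let $\varphi\in C^\infty(\overline U)$ solve $(\Delta-V)\varphi=S+R$, where
\[
\|\varphi\|_{L^\infty(U)}\le K,\qquad\|S\|_{C^n(\overline U)}\le K,\qquad|R|\le K|\tau|^\sigma ,
\]
and $S$ is smooth. Then $\|I(V\varphi)\|_{\sigma+1/2}\le CK$.
\end{lemma}

\begin{proof}
For $\delta=2^{-l}r_0$, $l\ge0$, let $R_\delta$ be equal to $R$ on $\{\delta/2\le|\tau|<\delta\}$ and to zero elsewhere. Let $\varphi_\delta$ solve $(\Delta-V)\varphi_\delta=R_\delta$ in $U$ with zero boundary values. By \eqref{levelset} and the embedding $W^{2,5/4}\subset C^0$,
\[
\|\varphi_\delta\|_{L^\infty}\le C\|R_\delta\|_{L^{5/4}}\le CK\delta^{\sigma+3/4}.
\]
Let $z\in U$ with $|\tau(z)|\le\delta/4$. Since $|\nabla\tau|\le C\dist(\cdot,p)$, the ball around $z$ of radius
\[
\frac{\delta}{C(\sqrt\delta+\dist(z,p))}
\]
lies in $\{|\tau|<\delta/2\}$, where $(\Delta-V)\varphi_\delta=0$. By interior estimates, the function $V\varphi_\delta/(CK\delta^{\sigma+3/4})$ satisfies the hypotheses of Lemma \ref{expansion} at scale $\delta/4$. Therefore
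\[
\|I(V\varphi_\delta)\|_{\sigma+1/2}\le CK\delta^{1/4}(1+|\log\delta|),
\]
which is summable over $l$. The remainder $\varphi^0=\varphi-\sum_\delta\varphi_\delta$ is bounded by $CK$ and solves $(\Delta-V)\varphi^0=S$. Its $C^n$ norm on $\{|\tau|\le r_0/2\}$ is thus at most $CK$. Take $n=2\lceil\sigma+\frac12\rceil$ and apply Lemma \ref{expansion} to $V\varphi^0$ at scale $r_0/2$.
\end{proof}

\subsection{On the proof of Theorem \ref{rigid}}
Let $u_k=\Psi_k^*(u+t_kh_k)$ be steady, with $t_k,h_k,\Psi_k$ as in (i). For now we make no assumption on $\Pi_N(u_k-u)$. Constants $C$ do not depend on the sequence, while terms $o(1)$ may. Set
\[
\epsilon_k=t_k+\|u_k-u\|_{W^{1,4}},\qquad v_k=\frac{u_k-u}{\epsilon_k},
\]
\[
\eta_k=\curl v_k,\qquad\theta_k=\frac{t_k}{\epsilon_k}\curl h_k .
\]
The vorticity of $u_k$ is
\begin{equation}\label{orbit}
\omega_k=\omega+\epsilon_k\eta_k=\tilde\omega_k\circ\Psi_k,\qquad\text{where }\tilde\omega_k=\omega+\epsilon_k\theta_k .
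\end{equation}
Since $u_k-u$ tends to $0$ in $C^\infty$ and is $O(\epsilon_k)$ in $L^4$, interpolation shows that for every $n$ and every $\nu>0$,
\begin{equation}\label{moderate}
\|v_k\|_{C^n}+\|\eta_k\|_{C^n}+\|\theta_k\|_{C^n}\le\epsilon_k^{-\nu}\qquad\text{for large }k.
\end{equation}
Subtracting the steady equations for $u_k$ and $u$, we get
\begin{equation}\label{lin}
mY\eta_k+v_k\cdot\nabla\omega=\rho_k,\qquad \rho_k:=-\epsilon_kv_k\cdot\nabla\eta_k\to0\ \text{ in }C^\infty .
\end{equation}
Wherever $v_k=\nabla^\perp\varphi_k$, this reads
\begin{equation}\label{lin2}
Y(m\eta_k-\varphi_k)=\rho_k .
\end{equation}

\subsubsection{The averages of the vorticity}
We first linearize the constraint \eqref{orbit}.

\begin{lemma}\label{casimir}
There are functions $\kappa_k$, constant on each $M_e$, such that $E_k=I\eta_k-I\theta_k-\kappa_k$ satisfies $\|E_k/T\|_{L^4(M)}\to0$ and $\|E_k\|_\sigma\to0$ for every $\sigma$. Moreover,
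\begin{equation}\label{kappa}
|\kappa_k|\le C\big(\|v_k\|_{L^\infty}+\|\theta_k\|_{L^4}\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $e$. Let $\beta=\epsilon_k^{1/3}$ and $J=[c_e^-+2\beta,c_e^+-2\beta]$. For large $k$, both $\omega_k$ and $\tilde\omega_k$ are within $\epsilon_k^{1/2}$ of $\omega$ in $C^1$. By \eqref{basic}, they increase strictly along the gradient lines of $\omega$ in $M_e\cap\{r\ge\beta\}$. So $M_e\cap\omega_k^{-1}(J)$ is a compact annulus and a connected component of $\omega_k^{-1}(J)$. The same holds for $\tilde\omega_k$. The map $\Psi_k$ sends components to components and tends to the identity, so it sends the first annulus onto the second. Hence, for smooth $g$ supported in $J$,
\[
\int_{M_e}g(\omega+\epsilon_k\eta_k)=\int_{M_e}g(\omega+\epsilon_k\theta_k).
\]
Taylor's formula, the co-area formula and \eqref{moderate} give
\[
\Big|\int g'(c)\,I(\eta_k-\theta_k)(c)\,dc\Big|\le C\epsilon_k^{1-2\nu}\|g''\|_{L^\infty}.
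\]
Let $c_e$ be the midpoint of $J$, and define $\kappa_k=I(\eta_k-\theta_k)(c_e)$ on $M_e$. Given a level $c$ with $r\ge3\beta$, let $g'$ be the difference of two mollifiers of radius $\beta$ centered at $c$ and at $c_e$. Using the last bound in \eqref{basic}, we find
\[
|E_k(c)|\le C\epsilon_k^{1-2\nu}\beta^{-2}+C\epsilon_k^{-\nu}\beta r^{-2}.
\]
If $r<3\beta$, we simply have $|E_k|\le C\epsilon_k^{-\nu}T\le C\epsilon_k^{-\nu}\beta r^{-2}$. Thus, for every $\nu>0$ and large $k$,
\begin{equation}\label{Ek}
|E_k|\le\min\big(\epsilon_k^{1/4}r^{-2},\ C\epsilon_k^{-\nu}T\big).
\end{equation}

Use the first bound where $r\ge\epsilon_k^{1/16}$, and the second bound with \eqref{levelset} elsewhere. For small $\nu$ this gives $\|E_k/T\|_{L^4}\to0$. Next let $\sigma>0$. By Lemma \ref{expansion} and \eqref{moderate}, $\|E_k\|_{\sigma+1}\le C\epsilon_k^{-\nu}$. Lemma \ref{interp} with $s=\epsilon_k^\gamma$, where $\nu<\gamma<\frac1{4(\sigma+2)}$, gives $\|E_k\|_\sigma\to0$.

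Finally, fix $\zeta\in C_c^\infty(c_e^-,c_e^+)$ with integral $1$. By \eqref{Ek}, $\kappa_k=\int_{M_e}\zeta(\omega)(\eta_k-\theta_k)+o(1)$ on $M_e$. Integrating by parts in $\eta_k=\curl v_k$ gives \eqref{kappa}.
\end{proof}

\subsubsection{The choice of $N$}
\begin{lemma}\label{global}
There is $N$, depending only on $u$, such that $\Pi_Nv_k\to0$ implies
\[
\|v_k\|_{W^{1,4}}\le C\|\theta_k\|_{L^4}+o(1).
\]
\end{lemma}

\begin{proof}
We split $\eta_k$ into its average and its oscillation along the level curves.

\noindent\emph{Estimate of $P\eta_k$.} We have $P\eta_k=P\theta_k+(\kappa_k+E_k)/T$. By Lemma \ref{casimir},
\[
\|P\eta_k\|_{L^4}\le C(\|v_k\|_{L^\infty}+\|\theta_k\|_{L^4})+o(1).
\]

\noindent\emph{Estimate of $\eta_k-P\eta_k$.} Integrating \eqref{lin} along a regular level curve $\gamma$ gives
\[
|m|\osc_\gamma\eta_k\le C\|v_k\|_{L^\infty}+T\|\rho_k\|_{L^\infty}.
\]
Since $T\in L^4(M)$, this is sufficient away from the zeros of $m$. Near a curve $\{\omega=c_0\}$ on which $m=0$, use coordinates $c=\omega$ and $\vartheta\in\mathbb R/\mathbb Z$ with $Y=T^{-1}\partial_\vartheta$. On the universal cover of this annulus we can write $v_k=\nabla^\perp\varphi_k$. For $|\vartheta-\vartheta'|\le1$, equation \eqref{lin2} gives
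\[
m(c)\big(\eta_k(c,\vartheta)-\eta_k(c,\vartheta')\big)=\varphi_k(c,\vartheta)-\varphi_k(c,\vartheta')+T(c)\int_{\vartheta'}^{\vartheta}\rho_k(c,\cdot).
\]
The right side vanishes at $c_0$, because the left side does. Its $c$-derivative is at most $C\|v_k\|_{L^\infty}+C\|\rho_k\|_{C^1}$. Since $m'(c_0)\ne0$, we can divide by $m(c)$. Altogether,
\[
\|\eta_k-P\eta_k\|_{L^4}\le C\|v_k\|_{L^\infty}+o(1).
\]

The two estimates and the div-curl estimate yield a constant $C_0$, depending only on $u$, such that
\[
\|v_k\|_{W^{1,4}}\le C_0(\|v_k\|_{L^\infty}+\|\theta_k\|_{L^4})+o(1).
\]
It remains to choose $N$ such that $\|v\|_{L^\infty}\le\frac1{2C_0}\|v\|_{W^{1,4}}+N|\Pi_Nv|$ for all $v$. Such an $N$ exists. Otherwise, the compactness of $W^{1,4}\subset C^0$ would give a field with $\|v\|_{L^\infty}=1$ and $\Pi_Nv=0$ for every $N$.
\end{proof}

\subsubsection{Proof of part (i)}
Let $\mathcal C$ be the set of $h\in\mathcal X$ whose vorticity $\theta=\curl h$ satisfies
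\begin{equation}\label{cone}
|b_j(I\theta)|\le C_j\Big(|a_j(I\theta)|+\|I\theta\|_{j-1/4}+\|\theta\|_{L^4}\Big)\qquad\text{for all }j\ge1 .
\end{equation}The constants $C_j$ depend only on $u$ and $j$, and are produced by the argument below. All terms in \eqref{cone} are continuous seminorms on $\mathcal X$. So $\mathcal C$ is closed and invariant under multiplication by scalars.

Assume now that $\Pi_N(u_k-u)=o(t_k)$. Then $\Pi_Nv_k\to0$. Pass to a subsequence with $t_k/\epsilon_k\to\lambda$. Since $t_k/\epsilon_k+\|v_k\|_{W^{1,4}}=1$, Lemma \ref{global} shows that $\lambda>0$. It therefore suffices to prove \eqref{cone} for $\theta=\lambda\curl h$, which is the $C^\infty$ limit of $\theta_k$. Fix $j\ge1$ and put
\[
K=\|I\theta\|_{j-1/4}+\|\theta\|_{L^4}.
\]

The homology of $\overline U$ is generated by its boundary curves, and $u$ is tangent to them. For large $k$, each of them is homotopic to a nearby level curve of $\omega_k$, to which $u_k$ is tangent. So $v_k$ has zero flux through every cycle of $\overline U$. We can thus write $v_k=\nabla^\perp\varphi_k$ on $\overline U$, with $\varphi_k(p)=0$. By Lemmas \ref{casimir} and \ref{global},
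\begin{equation}\label{low}
\|\varphi_k\|_{L^\infty(U)}+|\kappa_k|\le CK+o(1).
\end{equation}
Let $G_k=\eta_k-V\varphi_k=(\Delta-V)\varphi_k$. By \eqref{lin2}, $YG_k=V\rho_k\to0$ in $C^\infty(\overline U)$. Apply Lemma \ref{division} and put
\[
\widetilde G_k=G_k-G_k'=q_k(\tau)+\tau^{j+1}G_k'',\qquad q_k(\tau)=\sum_{i\le j}q_{k,i}\tau^i.
\]
Lemmas \ref{expansion} and \ref{casimir} give, in every norm $\|\cdot\|_\sigma$,
\begin{equation}\label{identity}
I\widetilde G_k=I\theta+\kappa_k-I(V\varphi_k)+o(1).
\end{equation}

For each fixed $k$, $I\widetilde G_k=q_k(\tau)T+O(r^{j+1}|\log r|)$. So $I\widetilde G_k$ and $q_k(\tau)T$ have the same coefficients up to order $j$. Since $a_0(T)\neq0$, the $q_{k,i}$ are recovered from the logarithmic coefficients by a triangular system. This proves
\begin{equation}\label{triangular}
|q_{k,i}|\le C\sum_{l\le i}|a_l(I\widetilde G_k)|\quad(i\le j),\qquad |b_j(I\widetilde G_k)|\le C\sum_{l\le j}|a_l(I\widetilde G_k)| .
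\end{equation}

We claim that
\begin{equation}\label{induction}
\|I(V\varphi_k)\|_\sigma\le CK+o(1)\qquad\text{for all }\sigma\le j+\tfrac14 .
\end{equation}
For $\sigma=-\frac14$ this follows from \eqref{low} and \eqref{basic}. Suppose that it holds for some $\sigma\le j-\frac14$. Then $\|I\widetilde G_k\|_\sigma\le CK+o(1)$ by \eqref{identity}. Let $q_k^\sigma$ be the part of $q_k$ of degree less than $\sigma$. By \eqref{triangular}, its coefficients are at most $CK+o(1)$.

Put $R_k=\widetilde G_k-q_k^\sigma(\tau)$. Then $\|IR_k\|_\sigma\le CK+o(1)$, and all coefficients of $IR_k$ of order less than $\sigma$ vanish. Also $YR_k=\tau^{j+1}YG_k''$. Consequently
\[
|R_k|\le\frac{|IR_k|}{T}+T\,r^{j+1}\|YG_k''\|_{L^\infty}\le(CK+o(1))\,r^\sigma .
\]
We have $(\Delta-V)\varphi_k=\big(q_k^\sigma(\tau)+G_k'\big)+R_k$. Lemma \ref{key} now gives \eqref{induction} for $\sigma+\frac12$, and the claim follows by induction.

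With $\sigma=j+\frac14$, the claim bounds all coefficients of $I(V\varphi_k)$ of order at most $j$. Using \eqref{identity}, then \eqref{triangular}, then \eqref{identity} again, we obtain
\[
|b_j(I\theta)|\le C\sum_{l\le j}|a_l(I\widetilde G_k)|+CK+o(1)\le C|a_j(I\theta)|+CK+o(1).
\]
Letting $k\to\infty$ gives \eqref{cone}. \qed

\subsubsection{Proof of part (ii)}
Near a regular point of $\Sigma$, choose a flow box with coordinates $(\tau,s)$ in which $Y=\partial_s$. The area element is $d\tau\,ds$. Let $\zeta(s)$ be a bump function of integral $1$ supported in the $s$-range of the box. Given $n$, choose $\chi_1,\dots,\chi_n\in C_c^\infty(-1,1)$ with $\int\chi_j=0$ and $\chi_j(z)=z^j$ near $0$. For $\xi\in\mathbb R^n$ and small $\delta$, define
\[
\theta_\xi=\chi(\tau/\delta)\,\zeta(s),\qquad\chi=\sum_{j=1}^n\xi_j\chi_j .
\]
This function has mean zero and is supported in the box. So it is the vorticity of $h_\xi=\nabla^\perp\Delta^{-1}\theta_\xi\in\mathcal X$, where we use Dirichlet conditions if $\partial M\neq\emptyset$. The three components of $I\theta_\xi$ are $\chi(r/\delta)$, $\chi(-r/\delta)$ and $0$. For $1\le j\le n$ it follows that
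\[
a_j(I\theta_\xi)=0,\qquad|b_j(I\theta_\xi)|\ge|\xi_j|\delta^{-j},
\]
\[
\|I\theta_\xi\|_{j-1/4}+\|\theta_\xi\|_{L^4}\le C|\xi|\delta^{-j+1/4},
\]
with $C$ depending on $n$ but not on $\delta$. If $h_\xi\in\mathcal C$, then \eqref{cone} gives $|\xi|\le C\delta^{1/4}|\xi|$. For small $\delta$ this forces $\xi=0$. The proof of Theorem \ref{rigid} is complete. \qed

\subsection{Concluding the proof of Theorem \ref{main2}}
Let
\[
Z=\{(w,\Phi)\in\mathcal G\times\mathcal D:\ \Phi^*w\text{ is steady}\}.
\]
Since $\mathcal H\setminus\mathcal G$ is nowhere dense, it suffices to show that the projection of $Z$ to $\mathcal X$ is meagre. Fix a countable dense subset of $\mathcal X$. Call a linear map $\Lambda:\mathbb R^{N+1}\to\mathcal X$ \emph{rational} if it sends the standard basis into this subset. There are countably many such maps.

Let $(w,\Phi)\in Z$, and let $N,\mathcal C$ be given by Theorem \ref{rigid} for $u=\Phi^*w$. Since $\mathcal C$ is closed and the unit sphere is compact, part (ii) provides a rational $\Lambda$ with $\Phi^*\Lambda\xi\notin\mathcal C$ for all $|\xi|=1$. We claim that there is an integer $l$ with the following property. If $(w',\Phi')\in Z$ and $\xi\in\mathbb R^{N+1}$ satisfy
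\begin{equation}\label{close}
d(\Phi',\Phi)<\frac1l,\qquad0<|\xi|<\frac1l,\qquad d\Big(\frac{w'-w-\Lambda\xi}{|\xi|},\,0\Big)<\frac1l,
\end{equation}
then
\begin{equation}\label{separate}
\big|\Pi_N\big((\Phi')^*w'-\Phi^*w\big)\big|\ge\frac{|\xi|}{l}.
\end{equation}
Otherwise, take a counterexample $(w_k,\Phi_k,\xi_k)$ for each $l=k$, and pass to a subsequence with $\xi_k/|\xi_k|\to\xi$. Part (i) applies with
\[
t_k=|\xi_k|,\qquad h_k=\Phi^*(w_k-w)/t_k,\qquad\Psi_k=\Phi^{-1}\circ\Phi_k,
\]
because $\Psi_k^*(u+t_kh_k)=\Phi_k^*w_k$. It gives $\Phi^*\Lambda\xi\in\mathcal C$, a contradiction.

As $\mathcal D$ is separable, $Z$ is a countable union of sets $Z'$ such that:
\begin{itemize}
\item the same $N,\Lambda,l$ work for all points of $Z'$;
\item $d(\Phi,\Phi')<1/l$ for any two points of $Z'$;
\item $\Pi_N\Phi^*w$ is bounded on $Z'$.
\end{itemize}
Suppose that the projection of some $Z'$ is dense in a non-empty open set. That set contains $w_0+\Lambda([0,b]^{N+1})$ for some $w_0$ and some $b>0$ with $b\sqrt{N+1}<1/l$. Take a grid of $n^{N+1}$ points $\xi$ in this cube, with spacing $b/n$. For each of them choose $(w_\xi,\Phi_\xi)\in Z'$ with $w_\xi$ close to $w_0+\Lambda\xi$. If the approximation is good enough, \eqref{close} holds for every pair of these points, with the difference of the two grid points in place of $\xi$.

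By \eqref{separate}, the $n^{N+1}$ points $\Pi_N\Phi_\xi^*w_\xi$ are at mutual distance at least $b/(nl)$. They lie in a bounded subset of $\mathbb R^N$ that does not depend on $n$, and such a set contains only $O(n^N)$ points with this separation. For large $n$ this is a contradiction. Hence each $Z'$ has nowhere dense projection, and Theorem \ref{main2} follows. \qed

\appendix
\section{}
We prove here the four lemmas that were postponed.

\subsection{Proof of Lemma \ref{normal}}
We use the isochore Morse lemma \cite{CV}. It states that near a non-degenerate extremum of a smooth function $g$ there are smooth coordinates $y$, preserving the area form, in which $g$ is a smooth function of $|y|^2$ with non-zero derivative. In these coordinates $A_g=\pi|y|^2$. Elsewhere, the enclosed area is a smooth function of the level, with derivative $\pm T_g\neq0$. So $A_g$ is smooth on $\overline\Omega$, and $g=W_g(A_g)$ with $W_g$ as claimed.

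Every non-constant orbit of $\nabla^\perp A_g$ has period $1$. Extend a short segment of the positive $y_1$-axis to a smooth arc that is transverse to the level curves and ends on $\partial\Omega$. Send the point of the arc with $A_g=a$ to $(\sqrt{a/\pi},0)$. Extend this map so that it conjugates the flow of $\nabla^\perp A_g$ to the rotation with angular velocity $2\pi$. The resulting map $\Theta_g$ equals $y$ near the critical point. It preserves the area form, which on both sides is $da\wedge dt$, with $t$ the flow time. \qed

\subsection{Proof of Lemma \ref{expansion}}
Let $J=\lceil\sigma\rceil$, $L_\delta=1+|\log\delta|$ and $s=r/\delta$. We first show that for $r\le\delta$,
\begin{equation}\label{scaled}
I\phi(r)=\sum_{i<J}(\alpha_i\log s+\beta_i)s^i+O(L_\delta s^\sigma),\qquad|\alpha_i|\le C,\quad|\beta_i|\le CL_\delta .
\end{equation}
Put $f=\mu\phi$ and cut the level curve into pieces of three kinds. We describe those in the quadrant $x,y>0$, the others being the same.

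\emph{The square $x,y\le\sqrt\delta$.} The function $\tilde f(x,y)=f(\sqrt\delta x,\sqrt\delta y)$ is bounded in $C^{2J}([0,1]^2)$. The contribution of this piece is
\[
\mathcal I\tilde f(s)=\int_s^1\tilde f(x,s/x)\frac{dx}x .
\]
Write $\tilde f=\tilde f(0,0)+xf_1(x)+yf_2(y)+xyf_3(x,y)$. Here $f_1,f_2$ lose one derivative and $f_3$ loses two. Then
\[
\mathcal I\tilde f(s)=-\tilde f(0,0)\log s+\int_s^1(f_1+f_2)+s\,\mathcal If_3(s).
\]
Iterate this $J$ times and expand the middle terms by Taylor's formula. We get an expansion as in \eqref{scaled}, with bounded coefficients and remainder $O(s^J(1+|\log s|))$.

\emph{The arms $\sqrt\delta\le x\le\ell$ and $\sqrt\delta\le y\le\ell$.} The first contributes
\[
\int_{\sqrt\delta}^\ell f(x,r/x)\frac{dx}x .
\]
On this arm $|\partial_y^if|\le C(x/\delta)^i$. So the $i$-th derivative of the integral on $0\le r\le\delta$ is at most $CL_\delta\delta^{-i}$, and Taylor's formula applies. The second arm is symmetric.

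\emph{The arcs outside the coordinate square.} They depend smoothly on $r\in[0,\delta]$. The $i$-th derivative of their contribution is at most $C\delta^{-i}$.

This proves \eqref{scaled}. For $r>\delta$, both $I\phi$ and each term of the sum are $O(L_\delta s^\sigma)$, since $s>1$ and $\log s\le L_\delta$. So \eqref{scaled} holds for all $r<r_0$. Substituting $s=r/\delta$ gives the bound on $\|I\phi\|_\sigma$. For $\phi=1$, each passage through the central square contributes $-\mu(p)$ to $a_0$, and the other pieces contribute nothing. Each of the three families of curves passes at least once. \qed

\subsection{Proof of Lemma \ref{interp}}
Let $L_s=1+|\log s|$ and $K=s^{\sigma+1}\|E\|_{\sigma+1}+\sup_{r\ge s}|E|$. The sum $\sum_{i<\sigma+1}(a_i\log r+b_i)r^i$ is bounded by $CK$ on $[s,2s]$. The functions $z^i$ and $z^i\log z$ are linearly independent on $[1,2]$. Setting $r=sz$, we obtain
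\[
|a_i|+|b_i|\le CKL_ss^{-i},\qquad i<\sigma+1 .
\]
For $r\le s$, the remainder $E_\sigma$ is the sum of $E_{\sigma+1}$ and the term with $i=\lceil\sigma\rceil$. For $r\ge s$, it is $E$ minus the terms with $i<\sigma$. In both cases $|E_\sigma(r)|\le CKL_s^2(r/s)^\sigma$. Hence $\|E\|_\sigma\le CKL_s^2s^{-\sigma}$. \qed

\subsection{Proof of Lemma \ref{division}}
It suffices to treat $j=0$, since the result can then be applied again to $G_k''$. Away from $p$, the field $Y$ is non-zero and tangent to $\Sigma$. On the $x$-axis we have $\partial_xG_k=\pm\mu\,YG_k/x$, and similarly on the $y$-axis. Thus $G_k-G_k(p)$ tends to $0$ in $C^\infty$ along $\Sigma$, including along both branches through $p$.

Near $p$, extend this restriction by $G_k(x,0)+G_k(0,y)-2G_k(p)$. Near the other points of $\Sigma$, extend it as a constant along transversals. A fixed partition of unity gives $G_k'\to0$ in $C^\infty(\overline U)$ with $G_k'=G_k-G_k(p)$ on $\Sigma$.

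Since $\tau=xy$ near $p$ and $\nabla\tau\neq0$ elsewhere, every smooth function vanishing on $\Sigma$ is divisible by $\tau$. The division is continuous in $C^\infty(\overline U)$. So $G_k-G_k(p)-G_k'=\tau G_k''$ with $G_k''$ smooth. Finally, $\tau YG_k''=YG_k-YG_k'\to0$, and therefore $YG_k''\to0$. \qed

\end{document}
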